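\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newcommand{\BC}{\mathbb C}\newcommand{\BZ}{\mathbb Z}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BD}{\mathbb D}\newcommand{\BF}{\mathbb F}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CO}{\mathcal O}\newcommand{\CH}{\mathcal H}\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}\newcommand{\CR}{\mathcal R}
\newcommand{\FM}{\mathfrak M}\newcommand{\FN}{\mathfrak N}\newcommand{\FP}{\mathfrak P}
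\newcommand{\FQ}{\mathfrak Q}\newcommand{\FX}{\mathfrak X}\newcommand{\FG}{\mathfrak G}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}\newcommand{\sL}{\mathsf L}\newcommand{\sN}{\mathsf N}
\newcommand{\sa}{\mathsf a}\newcommand{\sd}{\mathsf d}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\ch}{\mathrm{ch}}\newcommand{\td}{\mathrm{td}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}

\title[S-duality via orthogonal wall-crossing]{S-duality for rank zero Donaldson--Thomas invariants via orthogonal wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a Calabi--Yau threefold $X$ whose Picard group is generated by an ample class $H$, we prove that the generating series of Joyce--Song invariants of two-dimensional sheaves in class $rH$ is a mock modular form of weight $-3/2$ and depth at most $r-1$, for every $r$. This is the S-duality conjecture for these threefolds, the quintic among them. The proof counts orthogonal complexes of rank two on the product of $X$ with an elliptic curve, along a path of stability conditions whose two end chambers are empty. We compute the contribution of zero-dimensional orthogonal sheaves exactly, and then identify the vanishing of the total wall-crossing with the obstruction to modularity.
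\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Wall-crossing formulas describe how enumerative invariants change with the stability condition. Karpov and Moreira \cite{KM} showed that they can be read off from the stacks of semistable objects, also in non-standard hearts, once these stacks are quasi-smooth and have proper good moduli spaces. They ask for extensions to self-dual objects and to Calabi--Yau fourfolds. One purpose of such a theory is to prove structural properties of generating series, the standard example being rationality. In this paper we prove modularity, using a wall-crossing that involves both extensions.

Let $X$ be a smooth projective threefold with $K_X\cong\CO_X$, $H^1(\CO_X)=0$ and $\Pic X=\BZ H$, with $H$ ample. Put $\kappa=H^3$ and $c=c_2(X)\cdot H$. Let $\Omega(r,\beta,\chi)\in\BQ$ be the Joyce--Song invariant \cite{JS} of Gieseker semistable sheaves $F$ with
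\[\ch_0(F)=0,\qquad \ch_1(F)=rH,\qquad H\cdot\ch_2(F)=\beta\in\tfrac{\kappa r}2+\BZ,\qquad\chi(F)=\chi .\]
The series
\[h_{r,\beta}(\tau)=\sum_\chi\Omega(r,\beta,\chi)\,q^{\frac{\beta^2}{2\kappa r}+\frac{cr}{24}-\chi},\qquad q=e^{2\pi i\tau},\]
depends only on $\beta$ modulo $\kappa r$. The \emph{S-duality conjecture} says that $h_1$ is a vector valued modular form \cite{MSW,GSY,DM}, and that $h_r$ is a mock modular form of higher depth with a specific completion \cite{AP,AMP}. See \cite[Section 2]{AB} for the statement in Picard rank one.

The conjecture has passed many numerical tests, now up to $r=3$ \cite{AFKPS,AFKPS2,AKP}. Modularity is known for fibre classes of K3 fibrations \cite{GS}. Noether--Lefschetz theory suggests an approach for irreducible classes \cite{FT}, and the hyperplane class of the quintic is the subject of \cite{Sh}. For $r>1$ the supports can be reducible and non-reduced. Our argument does not examine the supports.

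\subsection{Summary of results}

\subsubsection{Mock modularity}
Let $\tau_2=\operatorname{Im}\tau$. For $s\geq\tau_2$ define recursively
\begin{equation}\label{eq:completion}
h_{r,\beta}(\tau;s)=h_{r,\beta}(\tau)+\sum_{\substack{r_1+r_2=r\\\beta_1+\beta_2=\beta}}\frac{(-1)^d\sqrt{2\varkappa}}{16\pi}\int_s^\infty\big(q^{-1}e^{-4\pi s'}\big)^{\frac{d^2}{2\varkappa}}\,h_{r_1,\beta_1}(\tau;s')\,h_{r_2,\beta_2}(\tau;s')\frac{ds'}{s'^{3/2}},
\end{equation}
where $r_i\geq1$, $d=r_1\beta_2-r_2\beta_1$ and $\varkappa=\kappa rr_1r_2$. The \emph{completion} is $\widehat h_{r,\beta}(\tau)=h_{r,\beta}(\tau;\tau_2)$. It satisfies
\[\partial_{\bar\tau}\widehat h_{r,\beta}=\frac1{32\pi i\,\tau_2^{3/2}}\sum(-1)^d\sqrt{2\varkappa}\;\bar q^{\,d^2/2\varkappa}\,\widehat h_{r_1,\beta_1}\widehat h_{r_2,\beta_2},\]
a quadratic holomorphic anomaly equation as predicted in \cite[Section 5]{AMP}.

\begin{thm}[proved in Section \ref{sec:mock}]\label{thm:A}
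For every $r\geq1$ the series $h_{r,\beta}$ converge on the upper half plane, and $\widehat h_r$ is modular of weight $-3/2$. Writing $\widehat h_r^{\,j}=\widehat h_{r,\beta}$ for $\beta=j+\kappa r^2/2$ and $j\in\BZ/\kappa r$, we have
\begin{align*}
\widehat h_r^{\,j}(\tau+1)&=e^{\pi i(\beta^2/\kappa r+cr/12)}\,\widehat h_r^{\,j}(\tau),\\
\widehat h_r^{\,j}(-1/\tau)&=-\frac{(-1)^{\chi(\CO_X(rH))}}{\sqrt{\kappa r}}\,(-i\tau)^{-3/2}\sum_{l\in\BZ/\kappa r}e^{-2\pi ijl/\kappa r}\,\widehat h_r^{\,l}(\tau).
\end{align*}
In particular $h_r$ is a mock modular form of depth at most $r-1$.
\end{thm}

This is the multiplier system of \cite[(2.10)]{AMP}. Holomorphic modular forms of negative weight vanish, so the finitely many polar terms of $h_1,\dots,h_r$ determine $h_r$.

\subsubsection{The wall-crossing torsor}
The invariants of each slope define a Kontsevich--Soibelman transformation, and tensoring by $\CO_X(H)$ permutes these transformations. They therefore glue to a torsor under a unipotent group on the Tate curve $\Gm/q^\BZ$. Theorem \ref{thm:A} is the analytic form of the following algebraic statement.

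\begin{thm}[=Theorem \ref{thm:modular}]\label{thm:B}
This torsor is the restriction of a torsor on the universal elliptic curve over $\mathcal M_{1,1}$.
\end{thm}

\subsubsection{Orthogonal complexes}
Let $E$ be an elliptic curve. On $X\times E$ we consider self-dual complexes $F$ with two-dimensional support, together with a section of $F(kH)$. Their stability depends on a real parameter, and nothing is semistable at either end of its range. On a wall, $F$ splits as $F_1\oplus F_0\oplus\BD F_1$. The summand $F_1$ brings in the invariants $\Omega$, and $F_0$ is again self-dual. Modular forms enter through the case where $F_0$ is zero-dimensional. That contribution is encoded in two series $q(a)$ and $u(a)$ in the equivariant parameter $a$ of $F_1$.

\begin{thm}[part of Theorem \ref{thm:points}]\label{thm:C}
The series $(du/da)^4E_4(q)$ and $(du/da)^6E_6(q)$ are polynomials in $u$.
\end{thm}

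\subsection{Analogy with Donaldson theory}
On a smooth surface in $|rH|$, a self-dual $F$ of rank two is an $\mathrm{SL}_2$-bundle up to a twist, and our wall-crossing is that of Mochizuki \cite{Mo}. G\"ottsche, Nakajima and Yoshioka \cite{GNY} evaluated his formula with the Seiberg--Witten curve with one flavour, and exploited its regularity in the mass parameter. Passing to self-dual complexes on the ambient space lets the surface move and degenerate, and the same regularity then forces modularity.

Several other ideas are borrowed. Theorem \ref{thm:C} is a version of Sen's description of an orientifold plane \cite{Sen}, studied by instanton calculus in \cite{BFGL,FMR}. We derive it from the theta function that G\"ottsche and Zagier \cite{GZ} attach to a ruled surface. The operators of Section \ref{sec:proof} specialize Joyce's vertex algebra \cite{Jo} and Bu's twisted modules \cite{Bu}. Flags are used as in \cite{Mo,Jo}, and Jouanolou devices as in \cite{BKLT}, where wall-crossing on fourfolds is proved for linear moduli problems. The criterion for modularity is that of Borcherds \cite{Bo}. From \cite{KM} we take the setting of stacks with good moduli spaces, but we work in cohomology and do not use non-abelian localization.

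\subsection{Scope and future directions}
The conjecture remains open for higher Picard rank. There, sheaves of equal slope can have non-zero Euler pairing, and the Tate curve has to be replaced by a power of it. We define the completion by \eqref{eq:completion} and do not rederive its expression in generalized error functions \cite{AP}.

\subsection{Notation and conventions}
We work over $\BC$. We put $Y=X\times E$, with projection $p$ to $X$. When $\xi$ runs over a second copy of $E$, the class of the diagonal is written $[\xi]$; note that $[\xi]^2=0$. All complexes have no negative self-extensions.

The $E_j$ are the normalized Eisenstein series, $\Pi=\prod_{n\geq1}(1-q^n)$ and $\Delta=q\Pi^{24}$. With $y=e^z$ and primes denoting $\partial_z$, we use
\[\wp=\frac1{z^2}+\frac{E_4}{240}z^2-\frac{E_6}{6048}z^4+\cdots,\qquad\sA=(y^{1/2}-y^{-1/2})\prod_{n\geq1}\frac{(1-q^ny)(1-q^n/y)}{(1-q^n)^2},\]
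as functions of $y$. We have $\sA(y/q)=-yq^{-1/2}\sA(y)$ and $\sA(y^2)=-\wp'\sA^4$. The function $z^{-1}\sA e^{-E_2z^2/24}$ is a power series in $E_4z^4$ and $E_6z^6$ with constant term $1$.

\section{Preliminaries: surface complexes and stability conditions}\label{sec:moduli}

In Sections \ref{sec:moduli}--\ref{sec:points} the Picard group of $X$ is arbitrary. Fix an ample $\BQ$-divisor $H$ and a line bundle $M$ on $X$, and put $\BD=R\mathcal Hom_Y(-,M)[2]$.

\subsection{Four moduli stacks}

\begin{definition}
A \emph{surface complex} is an object $F\in D^b(Y)$ supported on finitely many fibres $X\times\{\xi\}$, such that $\CH^0F$ is zero or pure of dimension two, $\CH^1F$ has finite length, and the other cohomology sheaves vanish. Its class is
\[\gamma=\ch(p_*F)e^{-c_1(M)/2}=\gamma_1+\gamma_2+\gamma_3,\qquad\gamma_i\in H^{2i}(X).\]
We put $\rho=H^2\gamma_1$, $\deg=H\gamma_2$, $\mu(\gamma)=\deg/\rho$ and $\chi=\int_X\gamma\,\td_X$.
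\end{definition}

A complex supported in dimension at most two on finitely many fibres is a surface complex exactly when $F$ and $\BD F$ lie in $D^{\leq1}$ and have $\CH^1$ of finite length. So surface complexes form an open substack of the stack of complexes. It is preserved by $\BD$, which sends $\gamma$ to $\gamma^\vee=\gamma_1-\gamma_2+\gamma_3$.

An \emph{orthogonal structure} on a complex $I$ is a non-degenerate symmetric form on $I[-1]$ with values in $M$; it identifies $I$ with $\BD I$. For a surface complex, it is a skew-symmetric pairing on the finite length module at each two-dimensional generic point of the support. Hence this module has even length, and its cyclic submodules are isotropic.

A \emph{pair} consists of a surface complex $F$, a line bundle $L$ on $Y$ algebraically equivalent to $\CO(kH)$, and a map $s\colon L^{-1}\to F$. For pairs we take $M=\CO_X$.

Consider the abelian category of diagrams $U\otimes L^{-1}\to G\to U'\otimes L[2]$, where $U,U'$ are vector spaces and $G$ is a sheaf of dimension at most two supported on fibres. For real $\mu,\delta$ put
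\[w_{\mu,\delta}=\deg G-\mu\rho(G)+\delta(\dim U-\dim U').\]
A diagram is \emph{semistable} if $w_{\mu,\delta}$ is zero on it and non-positive on its subobjects. Semistable diagrams form an abelian subcategory closed under extensions. A complex or pair is semistable if the diagram with $G=\CH^0F$ is. We obtain four stacks:
\begin{enumerate}
\item $\FM_\gamma$, of semistable surface complexes ($U=U'=0$, $\mu=\mu(\gamma)$);
\item $\FN_\gamma$, of semistable orthogonal surface complexes ($U=U'=0$, $\mu=0$);
\item $\FP^\mu_\gamma$, of semistable pairs ($U=\BC$, $U'=0$, with $\delta$ determined by $\mu$);
\item $\FQ^\delta_\gamma$, of semistable pairs with $F$ orthogonal ($U=U'=\BC$, maps $s$ and $\BD s$, $\mu=0$).
\end{enumerate}
Semistability is open by the usual argument with Grothendieck's lemma: over a discrete valuation ring, $\CH^0F$ is flat and its special fibre has finite colength in $\CH^0$ of the special fibre. The four stacks have finite type. Indeed, pure sheaves with fixed multiplicity and degree, with maximal slope bounded above and with $\chi$ bounded below, form a bounded family \cite{La}.

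We always bound the multiplicities that occur. By Grothendieck's lemma there is then an irrational $\mu_0>0$ such that $\mu(\CO_W)>-\mu_0$ for all pure surfaces $W$ supported on fibres within this bound. We assume $k>\mu_0$, and we use $\FP^\mu$ for $|\mu|\leq k-\mu_0$. The subobjects $(0,0,U')$ and $(U,\operatorname{im}s,0)$ show that
\begin{equation}\label{eq:empty}
\FQ_\gamma^\delta=\emptyset\quad\text{for }\delta<0\text{ and for }\delta\gg0 .
\end{equation}
The second one is a subobject because $\operatorname{im}s$ is isotropic.

\subsection{Good moduli spaces}

\begin{proposition}\label{prop:gms}
The four stacks have proper good moduli spaces. When one of the parameters $\mu,\delta,H$ lies on a wall, the stacks of the adjacent chambers are the GIT semistable loci for $\pm w$, where $w$ is the derivative of $w_{\mu,\delta}$ in that parameter.
\end{proposition}

\begin{proof}
By \cite[Theorem A]{AHH}, a stack of finite type with affine diagonal has a separated good moduli space if it is $\Theta$-reductive and S-complete. So let $R$ be a discrete valuation ring with uniformizer $\pi$. Let $B$ be $\Spec R[x]$ or $\Spec R[x,y]/(xy-\pi)$, with its $\Gm$-action. We must extend an equivariant semistable family $F^\circ$ from $B\setminus0$ to $B$. The line bundle, the section and the form will extend automatically, since $B$ is regular and $\Hom$ functors are affine.

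\emph{Step 1: Extending the sheaf.} The sheaf $\CH^0F^\circ$ is flat, so it extends to a flat sheaf $G$ over $B$ \cite[Section 7]{AHH}. Its central diagram is the associated graded of a filtration of a semistable diagram. Every step of this filtration has weight zero. For $R[x]$ this is because the weights are those over the generic point of $R$. In the other case a second, opposite filtration gives the reverse inequalities. So the central diagram is semistable. One-dimensional subsheaves have positive weight, so the central fibre of $G$ is pure away from finitely many points.

\emph{Step 2: Extending the complex.} By equivariance, the closure of the support of $\CH^1F^\circ$ meets $Y\times0$ in a finite set. Thus $G$ and $F^\circ$ glue to a complex $F'$ on the complement $j\colon V\to Y\times B$ of a finite subset of $Y\times0$. A surface complex has depth at least $1$ at points of dimension at most one. Hence $\operatorname{depth}_vF'+\dim\overline{\{v\}}\geq3$ for $v\in V$. By Grothendieck's finiteness theorem for local cohomology, $F=\tau_{\leq1}Rj_*F'$ is coherent. It has depth at least $3$ at the removed points. Its central fibre therefore lies in $D^{\leq1}$ and has depth at least $1$ there. So it is a surface complex, and it is semistable by Step 1.

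\emph{Step 3: Walls.} A filtration with semistable associated graded gives subdiagrams of weight zero. Conversely a saturated subdiagram of weight zero gives such a filtration, since the quotient of $F$ by a saturated subsheaf $F'\subset\CH^0F$ is a surface complex. In the orthogonal cases, a subdiagram maximizing $w$ still does so after intersecting it with its orthogonal, and we use $F'\to F'^\perp\to F$. The Hilbert--Mumford criterion now gives the second assertion.

\emph{Step 4: Properness.} Each point of $\FM_\gamma$ specializes to a direct sum of Gieseker semistable sheaves and a shifted sheaf of finite length. So its good moduli space is covered by finitely many projective schemes.

Given a point of $\FN_\gamma$ over the fraction field of $R$, extend it to $F_R$ in $\FM_\gamma$ after a base change. S-completeness joins $F_R$ to $\BD F_R$ over $xy=\pi$. By uniqueness, the restriction of this family to $x=y=\sqrt\pi$ is orthogonal. This proves the valuative criterion.

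For pairs we use induction on $\rho$ and on the walls, starting from the empty stacks at $\mu\ll0$ or $\delta<0$; the case $\rho=0$ is clear. A closed point on a wall is either semistable in the preceding chamber, or is a direct sum of points of stacks already treated. So the moduli space on the wall is proper. That of the next chamber is projective over it \cite[Theorem 13.6]{Al}.
\end{proof}

\subsection{Pairs as complexes}
To a point of $\FP^\mu$ we attach $I=\operatorname{Cone}(s)$. For a point of $\FQ^\delta$, the map $L^{-1}[-1]\to F[-1]$ is canonically isotropic, because $\operatorname{Sym}^2(L^{-1}[-1])=0$. Reduction along it gives an orthogonal complex $I$. It is filtered with subobject $L[1]$, middle piece $F$ and quotient $L^{-1}[1]$.

\begin{proposition}\label{prop:open}
These constructions identify $\FP^\mu$ and $\FQ^\delta$, up to nilpotents, with open substacks of the stacks of complexes and of orthogonal complexes.
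\end{proposition}

\begin{proof}
Since $\Hom(L[1],I)=\BC$ and $\Hom(L[1],I/L[1])=0$, the filtration is unique, also in families. So the map is a monomorphism. It remains to lift a deformation $I_R$ of $I$ over $R=\BC[[\pi]]$. We use only the following property:

\smallskip
($*$) no non-zero map $L\to F$ has image orthogonal to $s$.
\smallskip

It holds on $\FQ^\delta$, because such an image has slope greater than $k-\mu_0$. For the same reason it holds for $(F\oplus\BD F,s)$ when $(F,s)\in\FP^\mu$. So the case of $\FP^\mu$ follows by considering $I\oplus\BD I$.

Away from codimension two, $I_R[-1]$ is an orthogonal bundle of rank two. By purity it is $L_R\oplus L_R^{-1}$ there, for a line bundle $L_R$ on $Y_R$. Let $K$ be the fraction field. By self-duality $\CH^{-1}I_K$ is torsion free, and it meets $L_K$ in $L_K\otimes\CI_Z$ with $Z$ of codimension at least two. Consider
\[L_K\otimes\CO_Z\to L_K\otimes\CI_Z[1]\to I_K .\]
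If this is non-zero, semicontinuity gives a non-zero map $L\otimes\CO_{Z_0}\to I$, where $Z_0$ is the flat limit. There are no maps from $\CO_{Z_0}$ to a line bundle shifted by $1$. So we get a non-zero map $L\otimes\CO_{Z_0}\to F$ killed by $\BD s$, contradicting ($*$).

Hence the second arrow extends to $L_K[1]$. After scaling it gives a map $L_R[1]\to I_R$ that lifts the given one. This map is canonically isotropic, as $H^{\leq2}(L^{-2})=0$. Reduction along it produces the required deformation of $(F,s)$.
\end{proof}

We give $\FP^\mu$ and $\FQ^\delta$ the derived structure of these open substacks. This does not affect Proposition \ref{prop:gms}, whose criteria use reduced test schemes. All four stacks are now $(-2)$-shifted symplectic \cite{PTVV}; in the orthogonal case the form is restricted to the fixed locus of $\BD$.

\subsection{Orientations}
Analytically locally on the moduli stack, the support of $F$ lies over disjoint discs in $E$. Embed their union in $\BC$ by a flat coordinate. Then $\RHom_Y(F,F)[1]$ is the cone of an endomorphism of $\RHom_X(p_*F,p_*F)$. So the tangent complex is an extension of a \emph{half} $T^{1/2}$ by its shifted dual, where
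\[T^{1/2}=\RHom_X(p_*F,p_*F)[1]\ \text{ on }\FM,\qquad T^{1/2}=R\Gamma(X,\wedge^2p_*F\otimes M^{-1})\ \text{ on }\FN .\]
A half determines an orientation. The space of choices of the embedding is connected, so these orientations glue. For pairs we add $R\Gamma(F\otimes L)$ and $\tau_{\leq1}R\Gamma(\CO_Y)[1]$ to the half. Our convention is that a half which is a perfect obstruction theory gives its usual virtual class \cite[Section 8]{OT}. Exchanging a summand of rank $n$ with its dual changes the sign by $(-1)^n$.

At a graded point, the weight zero part of $T^{1/2}$ is the sum of the halves of the summands. Let $N^{>0}$ be the positive weight part of the tangent complex. We write
\[e(N^{1/2})=(-1)^ne(N^{>0}),\]
where $n$ is the rank of the negative weight part of $T^{1/2}$. For $F_\gamma\oplus F_0\oplus\BD F_\gamma$, with $F_\gamma$ of class $\gamma$ and weight $1$, Riemann--Roch gives
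\begin{equation}\label{eq:sign}
n=-\gamma_1\gamma_2-4\chi(\gamma)+\tfrac14c_2(X)\gamma_1-\gamma_2\cdot\gamma_1(F_0).
\end{equation}

\section{Averaged invariants and the wall-crossing formula}

Let $\FX$ be one of our stacks. We now define integrals over $\FX$ in the presence of strictly semistable objects.

\subsection{Virtual classes}

\begin{proposition}\label{prop:vir}
Let $f\colon W\to\FX$ be smooth, with $W$ a separated Deligne--Mumford stack of finite type. There is a class $[W]^\vir$, compatible with smooth pullback. Suppose that $W$ is proper, that $f$ is quasi-projective, and that $\Gm$ acts on $W$ over $\FX$ with a relatively ample linearization. Then
\[\int_{[W]^\vir}\alpha=\sum_{Z\subset W^{\Gm}}\int_{[Z]^\vir}\frac{\alpha}{e(N^{1/2})\,e(T_f^{\mathrm{mov}})},\]
where $Z$ is regarded as smooth over the stack of graded points of $\FX$.
\end{proposition}

\begin{proof}
Locally $f^*T_\FX$ has a self-dual resolution with an orthogonal bundle in degree $1$. The intrinsic normal cone gives a cone in this bundle, which is isotropic by the Darboux theorem \cite{BBBJ,OT}. Take an irreducible component of the intrinsic normal cone, with support $V\subset W$. Blow up the first non-zero Fitting ideal of the cokernel of the differential into degree $1$ on $V$; this ideal does not depend on the resolution. On the blow-up $\widetilde V$ the saturated image $K$ of that differential is a subbundle. So
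\[\CH^1(f^*T_\FX|_{\widetilde V})/\text{torsion}=K^\perp/K\]
is a globally defined oriented orthogonal bundle, and the component gives an isotropic cone in it. Apply the square root Gysin map of \cite{OT}, push forward to $W$, and sum with multiplicities. This defines $[W]^\vir$, and the construction commutes with smooth base change.

If $W$ is an affine scheme, $f^*T_\FX$ extends by $T_f$ and $T_f^\vee[-2]$ to a self-dual three-term obstruction theory of $W$, because the obstructions lie in higher coherent cohomology; compare \cite[Section 2]{BKLT}. The square root Gysin map is invariant under reduction by $K$, so our class is the Oh--Thomas class. The localization formula for it is \cite[Theorem 7.1]{OT}.

We reduce to that case. Choose representations $V_i$ of $\Gm$ that contain each relevant weight with large multiplicity, and integers $n_0\ll n_1\ll\cdots$. Let $U\to W$ parametrize resolutions of the universal complex of the form
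\[K'\to V_j\otimes\CO_Y(-n_j)\to\cdots\to V_0\otimes\CO_Y(-n_0),\]
with $K'$ a vector bundle, together with a surjection $V_{j+1}\otimes\CO_Y(-n_{j+1})\to K'$. Then $U$ is quasi-projective over a Quot scheme. It is built from $W$ by repeatedly choosing a map that is surjective on the top cohomology sheaf. Each choice is an open subset of a (higher) vector bundle stack, with complement of arbitrarily large codimension. The same description, with graded maps, holds for $U^{\Gm}\to W^{\Gm}$. Hence $U\to W$ is smooth, and pullback to $U^{\Gm}$ is injective on Borel--Moore homology. Replace $U$ by an equivariant Jouanolou device, so that it is affine.

By the concentration theorem $[W]^\vir$ is the pushforward of a unique localized class on $W^{\Gm}$. Pull this identity back to $U$ and compare with the formula on $U$. Both sides acquire the inverse Euler class of the moving part of $T_{U/W}$. Cancelling it and using injectivity proves the formula.
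\end{proof}

The proposition also applies over rigidified stacks, after passing to a finite gerbe.

\subsection{Framings}
A \emph{framing} is a vector bundle $\Phi$ on $\FX$, additive under direct sums and non-zero on non-zero summands. We also allow a finite collection of additive bundles which jointly have the last property.

\begin{lemma}
Any finite collection of our stacks has a common framing.
\end{lemma}

\begin{proof}
For $n'\gg n\gg0$ let $T$ be the kernel of a general map $\CO_X(n)^4\to\CO_X(n+n')$, and twist by a line bundle of degree $-1$ on $E$. We claim that $\Phi(I)=H^1(I\otimes T)$ works. We have $H^2(F\otimes T)=0$, because $H^2(F(n))=0$ and $H^1(F(n))=H^0(\CH^1F(n))$. For a non-zero element of $H^0(F(n))^4$, lying in $H^0(F\otimes T)$ imposes arbitrarily many conditions on the map as $n'$ grows. The family is bounded, so $H^0(F\otimes T)=0$ for a general map. Also $\chi(F\otimes T)<0$. In the same way $R\Gamma(L^{\pm1}\otimes T)$ is non-zero and sits in degree $2$.
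\end{proof}

Let $\Phi$ have rank $n$, and let $\mathrm{Fl}\to\FX$ be its bundle of full flags. Real numbers $\theta_1,\dots,\theta_n$, sorted in decreasing order, define a relatively ample class on $\mathrm{Fl}$. We add $v$ times a determinant line bundle whose weight on summands is an additive function $w$. In the non-orthogonal cases we make the total weight zero and rigidify. To do this we add a multiple of $\rho$, or of the length if $\rho=0$, or of $\dim U$ for pairs.

The semistable locus $\mathrm{Fl}^{\theta,v}$ has a good moduli space which is projective over that of $\FX$. A torus of rank $i$ in the stabilizer of a semistable point imposes $i$ independent linear conditions on $\theta$. So for generic parameters $\mathrm{Fl}^{\theta,v}$ is a proper Deligne--Mumford stack, and we put
\[\int_\FX^{\theta,v}\alpha=\frac1{n!}\int_{[\mathrm{Fl}^{\theta,v}]^\vir}\alpha\cdot e(T_{\mathrm{Fl}/\FX}).\]
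For pairs we also insert the point class of $\Pic^0(Y)$, which fixes $L$. Adding a further framing with very small weights does not change the integral, since a flag variety has Euler characteristic $n!$.

\begin{proposition}\label{prop:jump}
On a generic wall in the space of $(\theta,v)$, the polystable points with infinite stabilizer are the flagged decompositions $I_1\oplus I_0$, or $I_1\oplus I_0\oplus\BD I_1$ in the orthogonal case, in which $I_1$ has weight zero. When this weight passes from positive to negative, the integral increases by
\[\sum\frac1{\#}\Res_{a=0}\int_{\FX_1}^{\theta',v}\int_{\FX_0}^{\theta'',v}\frac\alpha{e(N^{1/2})}.\]
Here $a$ is the equivariant parameter of $I_1$, the weights $\theta$ are distributed among the summands, and $\#$ is the number of ways to distribute them.
\end{proposition}

\begin{proof}
On a generic wall the stabilizers have rank at most one, which forces the stated decompositions. The master space \cite{Th}, which is the semistable locus in a $\mathbb P^1$-bundle over $\mathrm{Fl}$, is then a proper Deligne--Mumford stack. Its fixed loci are the two adjacent quotients and the loci of decompositions. Apply Proposition \ref{prop:vir} and take the residue. The moving part of $e(T_{\mathrm{Fl}/\FX})$ cancels against the normal bundle, and its fixed part is the insertion for the summands. The factorials give $1/\#$.
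\end{proof}

\subsection{Averaging}

\begin{definition}
We let $\int^v_\FX\alpha$ be the expectation of $\int_\FX^{\theta,v}\alpha$ when the $\theta_i$ are independent and uniform in $[-1,1]$. We write $\int_\FX=\int_\FX^0$.
\end{definition}

Averaging removes the factor $1/\#$ and gives the summands independent weights. For $v\to\pm\infty$ we obtain the integrals over the adjacent chambers of Proposition \ref{prop:gms}. If $w$ vanishes on all summands of $I_0$, the integral over $\FX_0$ does not depend on $v$. The total jump is then a product of two averages.

Apply this to all the walls in $\delta$. There $I_1$ is a pair in $\FP^0$ and $I_0\in\FN$. Let $m$ be the first Chern class of $L$ at a point of $Y$, so that $I_1$ has weight $-m$. Then \eqref{eq:empty} gives our basic relation.

\begin{corollary}\label{cor:relation}
For any cohomology class $\alpha$ on the stack of orthogonal pairs of a fixed class,
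\[\sum\Res_{m=0}\int_{\FP^0}\int_{\FN}\frac{\alpha}{e(N^{1/2})}=0,\]
where the sum is over the decompositions of that class.
\end{corollary}

\section{Comparison with Joyce--Song invariants}

From now on we only integrate descendents, that is, polynomials in $m$ and in the K\"unneth components of the universal Chern character. We let $F_\gamma$ denote a family over $\xi\in E$ obtained by translating an object of class $\gamma$. Its twisted Chern character is $\gamma[\xi]$. For two such families $F,F'$ of weights $a,0$, and with $\chi$ the Euler form of $X$,
\begin{equation}\label{eq:twobody}
\frac1{e(N^{1/2})}=(-1)^{\chi(F',F)}\Big(1-\frac{\chi(F',F)}a\,[\xi=\xi']\Big).
\end{equation}
For a functional $\zeta$ on the descendents of pairs, put
\[(\mathsf e_\gamma\zeta)(\alpha)=-\Res_{a=0}\int_E\zeta\big(\alpha/e(N^{1/2})\big),\]
where the pair is replaced by its direct sum with $F_\gamma$ of weight $a$.

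\begin{proposition}\label{prop:JS}
Assume that the Euler form vanishes between the semistable classes of equal slope that occur. This holds if $\Pic X=\BZ H$, or if $\gamma_1$ is zero or indecomposable.
\begin{enumerate}
\item The integral $\int_{\FM_\gamma}^{\theta,v}$ is a multiple of $\int_E$ for the family $F_\gamma$, independent of the framing and the weights. If $\rho>0$ the multiple is $-\Omega(\gamma)$. In particular $\Omega(\gamma^\vee)=\Omega(\gamma)$.
\item The integrals $\int_\FN$ and $\int_{\FP^\mu}$ do not depend on the framing.
\item Put $\mathsf e_\mu=\sum_{\mu(\gamma)=\mu}\Omega(\gamma)\mathsf e_\gamma$. Then $\int_{\FP^{\mu+}}=\exp(\mathsf e_\mu)\int_{\FP^{\mu-}}$ and $\int_{\FP^\mu}=\exp(\frac12\mathsf e_\mu)\int_{\FP^{\mu-}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take first a framing defined by a bundle on $X$, so that $E$ acts on $W=\mathrm{Fl}^{\theta,v}$. The determinant of the pushforward of $F(j)$ to $E$ is an equivariant map to $\Pic^nE$, with $n\neq0$ for suitable $j$. If $W_0$ is a fibre, then $W_0\times E\to W$ is finite \'etale. By its construction the pullback of $[W]^\vir$ comes from $W_0$. As $[W]^\vir$ has dimension one, it is a combination of orbits. Two choices of framings and weights are joined by a generic path for the union of the framings. By induction on $\gamma$ and \eqref{eq:twobody}, all jumps along it vanish. Call the resulting multiple $-\Omega'(\gamma)$.

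For (2), join two framings by the weights $((1-\epsilon)\theta,\epsilon\theta')$ with $0<\epsilon<1$. Negating the weights assigned to the summand in $\FM_\gamma$ preserves their distribution, the time of the jump and $\Omega'$. It reverses the direction of the jump. So the expected jump is zero.

For (3) take $w=-\rho$. A summand of class $\gamma$ splits off when $v\rho(\gamma)$ equals the sum of its weights. This random time has an even probability density $p_\gamma$. Proposition \ref{prop:jump} gives
\[\frac d{dv}\int^v_{\FP^\mu}=\sum_{\mu(\gamma)=\mu}p_\gamma(v)\,\Omega'(\gamma)\,\mathsf e_\gamma\int^v_{\FP^\mu}.\]
These operators commute by \eqref{eq:twobody}. This proves (3) with $\Omega'$ in place of $\Omega$.

It remains to identify $\Omega'$. Taking $w=\chi$ and $v\gg0$ shows that it can be computed on the stack of Gieseker semistable sheaves. Over that stack consider the maps $s\colon\CO_{X\times\xi}(-n)\to F$ for $n\gg0$. They form an affine stack over it, with proper good moduli space. Since $\Ext^{\leq2}(F,\CO_{X\times\xi}(-n))=0$, taking cones is an open immersion into the stack of complexes.

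The same differential equation holds for this stack. For $v\ll0$ only $F=0$ is semistable. For $v\gg0$ the condition is that $s$ factors through no proper subsheaf with the same reduced Hilbert polynomial. The part of $F$ killed by the ideal of $\xi$ is such a subsheaf, so it is all of $F$. The moduli space is thus $E$ times the space of Joyce--Song pairs on $X$. Its half differs from the product obstruction theory by the line $\Ext^3$, so its class is $-PI(\gamma)\int_E$, where $PI$ is the pair invariant. By \eqref{eq:twobody},
\[1+\sum PI(\gamma)e^\gamma=\exp\sum(-1)^{\chi(\gamma(n))-1}\chi(\gamma(n))\,\Omega'(\gamma)e^\gamma .\]
By \cite[Theorem 5.27]{JS} the same identity holds with $\Omega$. Hence $\Omega'=\Omega$. Finally, $\BD$ identifies $\FM_\gamma$ with $\FM_{\gamma^\vee}$ and preserves the halves.
\end{proof}

\section{The zero-dimensional contribution}\label{sec:points}

\subsection{Generating functions}
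Let $R$ be a supercommutative $\BC$-algebra, and let $R'$ be the even part of $H^*(E)\otimes R$. Give $H^{2i}(X)$ and $H^{2i-1}(X)$ level $i$, and let $*$ act by $(-1)^i$ in level $i$. A \emph{source} is an even element $t(b)\in H^*(X)\otimes H^*(E)\otimes R[b]$ with $t(-b)=t(b)^*$, whose coefficients in $H^*(E)\otimes R$ are nilpotent. We write
\[t=t_0+t_1+t_2+t',\]
where $t_i$ is the component in $H^{2i}(X)$ and $t'$ is the component in $H^3(X)\oplus H^6(X)$. For a family $\BF$ and a class $\alpha\in H^*(Y)$ of level $i$, put
\[\langle\alpha b^j,\BF\rangle=j!\int_Y\alpha\,\big[\ch(\BF)e^{-c_1(M)/2}\big]_{j+4-i}.\]
On $F_\gamma$ with weight $a$ this gives $\langle t,F_\gamma\rangle=\int_Xt(a)\gamma$. Define
\[Z(t)=\sum_\gamma\Lambda^{-\chi(\gamma)}\int_{\FN_\gamma}\exp\tfrac12\langle t,\BF\rangle ,\]
and let $Z_0=1+O(\Lambda)$ be the part with $\gamma_1=0$.

\begin{lemma}\label{lem:universal}
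Let $\mathbf t$ be obtained from $t$ by applying $\partial_b^i$ in level $i$. Then
\[\log Z_0(t)=\int_Y\mathcal W_0(\mathbf t)+c_2(X)\mathcal W_2(\mathbf t)+c_3(X)\mathcal W_3(\mathbf t),\]
where the $\mathcal W_i$ are power series in $\Lambda$ and in the coefficients of $\mathbf t$, independent of $X$ and $M$.
\end{lemma}

\begin{proof}
The argument is in the spirit of \cite{Li,Re}. Use the framing $H^1(F)$. Call a coherent sheaf on $Y^n$ \emph{natural} if it is given, for all $(X,M)$, by a construction compatible with families of isomorphisms between formal neighbourhoods of finite subsets of $Y$. These isomorphisms must preserve $M$, the product structure and the volume forms.

The support of a natural sheaf is a union of diagonals. Filter the sheaf by the powers of the ideal of a maximal one. Away from smaller diagonals, the graded pieces are the bundles associated with representations of the jet groups. So they are iterated extensions of tensor bundles in $T_X$ and $M$. Two natural extensions of such a bundle differ by natural sheaves on smaller diagonals. By induction, the class of a natural sheaf is a universal combination of tensor bundles on diagonals.

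For sheaves of length $n$, the stack $\mathrm{Fl}^{\theta,0}$ over $\operatorname{Sym}^nY$ is natural in the same sense, and so are its tangent complex and its intrinsic normal cone. The orientation is natural because the Euler form vanishes on points. The square root Gysin map is defined by an isotropic flag bundle, a blow-up and Chern classes. So the construction in Proposition \ref{prop:vir} writes the virtual class as a combination of products of first Chern classes of natural line bundles on natural proper cycles. Pull these cycles back to $Y^n$.

On the product of such a cycle with $Y^l$, tensor powers of these line bundles with Adams operations of $l$ copies of the universal sheaf, and push forward to $Y^{n+l}$. The result is a combination of natural sheaves. For divisible exponents, Riemann--Roch on the coarse space shows that its Chern character is polynomial in the exponents. The top-dimensional part of each coefficient is one of our descendent classes. Hence $Z_0$ is a universal power series in the numbers $\int_Y$ of a product of coefficients of $\mathbf t$ and Chern classes of $X$ and $M$.

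By Proposition \ref{prop:JS}(2), $Z_0$ is multiplicative under disjoint unions of threefolds. Taking several copies of $X$ shows that $\log Z_0$ is linear in these numbers. By the same proposition $Z_0$ is unchanged when $M$ is multiplied by a square, so $c_1(M)$ can be set to zero.
\end{proof}

Consider $\BF=F_\gamma\oplus\BF_0\oplus\BD F_\gamma$, with $F_\gamma$ of weight $a$. The complex $N^{>0}[1]$ is $R\Gamma$ of $(\operatorname{Sym}^2F_\gamma\oplus F_\gamma\otimes\BF_0)\otimes M^{-1}$. Riemann--Roch gives
\begin{gather}
\frac{\exp\frac12\langle t,\BF\rangle}{e(N^{>0})}=(2a)^{8\chi-c_2\gamma_1/2}\,e^{\int_Xt(a)\gamma}\,\exp\tfrac12\langle t+s_\gamma,\BF_0\rangle,\label{eq:vertex}\\
s_\gamma=[\xi]\,\td_X\Big(\frac\gamma{a+b}+\frac{\gamma^*}{a-b}\Big),\notag
\end{gather}
where $\chi=\chi(\gamma)$ and $s_\gamma$ is expanded at $b=0$. We therefore put
\[X^\gamma_t(a)=\Lambda^{-2\chi}(2a)^{8\chi-c_2\gamma_1/2}\,e^{\int_Xt(a)\gamma}\,Z_0(t+s_\gamma)/Z_0(t).\]
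By Lemma \ref{lem:universal} and $[\xi]^2=0$, the logarithm of the last ratio is $\int_X(\gamma_1+\gamma_2\partial_a+\chi\,\mathrm{pt}\,\partial_a^2)G$. Here $G$ is the derivative of the integrand of Lemma \ref{lem:universal} in the direction $\partial_a(\frac1{a+b}+\frac1{a-b})$. Expanding $G$ in $H^{>0}(X)$ gives $X_t^\gamma=x^{\gamma_1}e^{z\cdot\gamma_2}q^{-\chi}$, with
\begin{equation}\label{eq:fields}
q=\frac{\Lambda^2e^{-t_0(a)+O(\Lambda)}}{(2a)^8},\qquad z=\partial_a\sL(\tilde t_1),\qquad\log x=\sL(t_2)+\tfrac12\mathsf Q(\tilde t_1,\tilde t_1)+c_2(X)\lambda .
\end{equation}
Here $\tilde t_1=\int_0^bt_1$, the operator $\sL(f)=f(a)+O(\Lambda)$ is linear on even polynomials, and $\mathsf Q$ is bilinear. The quantities $q,\sL,\mathsf Q,\lambda$ depend only on $t_0$, and not on $X$. We define
\[u=\sL(b^2),\qquad\omega=du/da,\qquad q^{1/2}=\Lambda(2a)^{-4}(1+\cdots).\]

\subsection{The exact solution}
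Call a series \emph{polynomial} if it lies in $R'[u][[\Lambda]]$.

\begin{theorem}\label{thm:points}\leavevmode
\begin{enumerate}
\item The series $\omega^2\wp(q^{1/2})$, $\omega^4E_4(q)$ and $\omega^6E_6(q)$ are polynomial.
\item The operator $\sL$ maps $R'[b^2][[\Lambda]]$ bijectively to $R'[u][[\Lambda]]$. In particular $z/\omega$ is polynomial.
\item For every divisor $D$, the series $x^D\exp(-E_2\,D\cdot z^2/24)\,(\Pi^2\omega)^{c_2\cdot D/2}$ and its inverse are polynomial.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:fields} we may choose $X$. Take a smooth Weierstrass Calabi--Yau threefold with section $S=\mathbb P^1\times\mathbb P^1$, and let $e_1,e_2$ be the rulings. Then $c_2\cdot S=-4$, the only divisor in the class $2S$ is $2S$, and every ample class of $S$ comes from one of $X$. Choose $M$ of odd degree on both rulings.

An orthogonal complex with $\gamma_1=2S$ is supported on one fibre. Functions act on its generic stalk by self-adjoint operators of a symplectic plane, hence by scalars. So $\CH^0F$ is a torsion free sheaf of rank two on $S$, of odd degree on both rulings. Such a sheaf is unstable when the polarization is close to either ruling \cite[Theorem 5.3.2]{HL}. As $H$ moves from one ruling to the other, the total wall-crossing therefore vanishes.

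The summands $F_\gamma$ that occur have $\gamma_1=S$, $\gamma_2=-ie_1+je_2$ and $\chi=-ij-l$, with $i,j\in\frac12+\BZ_{\geq0}$ and $l\geq0$. Their invariants are the Euler characteristics of $\operatorname{Hilb}^lS$, with generating series $\Pi^{-4}$. The sign \eqref{eq:sign} is constant. Take a source independent of $\xi$ with $\tilde t_1|_S=ge_1-fe_2$ and $t_2\cdot S=h$. Insert one descendent that restricts to the point class of $E$. Propositions \ref{prop:jump} and \ref{prop:JS} give
\begin{equation}\label{eq:ruled}
\Res_{a=0}\ e^{\sL(h)-\mathsf Q(f,g)-4\lambda}\,\Pi^{-4}\,\Theta(z_1,z_2)\,da=0,\qquad\Theta=\sum_{i,j}q^{ij}\sinh(iz_1+jz_2),
\end{equation}
where $z_1=\partial_a\sL(f)$ and $z_2=\partial_a\sL(g)$. We kept only the part that is odd in $a$.

Put $\Theta_1=\sum iq^{ij}=\frac12\eta(\tau)^8/\eta(\tau/2)^4$ and $\varrho=\Lambda^{-1/2}e^{-4\lambda}\Pi^{-4}\Theta_1$. The series $\varrho$ is even in $a$, and it is a non-zero constant modulo $\Lambda$ and nilpotents. The part of \eqref{eq:ruled} that is linear in $f=b^2$ says that
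\[\Res u^n\,\sL(h)\,\varrho\,du=0\qquad\text{for all }n\geq0\text{ and all }h.\]
So $\sL(h)\varrho$ is polynomial. With $h=1$ we see that $\varrho$ is an invertible polynomial. This gives (2). Now \eqref{eq:ruled} says that
\begin{equation}\label{eq:ruled2}
\omega^{-1}e^{-\mathsf Q(f,g)}\,\Theta(z_1,z_2)/\Theta_1\quad\text{is polynomial.}
\end{equation}

The Fourier expansion of Jacobi's function $\operatorname{sn}$ reads
\[\Theta(z_1,0)/\Theta_1=\big(\wp(e^{z_1})-\wp(q^{1/2})\big)^{-1/2}.\]
Taking $g=0$ and $z_1=\epsilon\omega$, and expanding in $\epsilon$, proves (1). Modular forms for $\Gamma^0(2)$ are generated by $\wp(q^{1/2})$ and $E_4$. So $\omega^n$ times any such form of weight $n$ is polynomial.

Both $\Theta_1^2$ and $q\partial_q\log\Theta_1-E_2/6$ are such forms. The first shows that $\Lambda^{-1/2}\omega^2\Theta_1$ is an invertible polynomial. Hence so is $e^{4\lambda}\Pi^4\omega^2$. For the second, take the part of \eqref{eq:ruled2} that is quadratic in $f$ and linear in $g$, and polarize in $f$ against $b^2$. It shows that $\mathsf Q(f,g)-\frac12z_1z_2\,q\partial_q\log\Theta_1$ is polynomial. Hence so is $\mathsf Q(f,g)-E_2z_1z_2/12$. With \eqref{eq:fields} these two facts give (3).
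\end{proof}

\begin{example}
In length one, $\FN=Y\times B\mu_2$ has virtual class $-\frac12[Y]$. At $t=0$ this gives $u=a^2+\Lambda/2a^2+O(\Lambda^2)$. Since $\wp(q^{1/2})=\frac1{12}+2q^{1/2}+\cdots$, we find
\[\omega^2\wp(q^{1/2})=\frac{a^2}3\Big(1-\frac\Lambda{a^4}\Big)\Big(1+\frac{3\Lambda}{2a^4}\Big)+O(\Lambda^2)=\frac u3+O(\Lambda^2),\]
in agreement with (1).
\end{example}

\section{From wall-crossing data to elliptic curves}\label{sec:torsor}

From now on $\Pic X=\BZ H$ and $M=\CO_X$. We write $\gamma=(r,\beta,\chi)$ and discard everything with $r>r_{\max}$. Note that $\kappa+c/2=6\chi(\CO_X(H))$.

\subsection{The torsor of a datum}
Put $X^\gamma=x^ry^\beta q^{-\chi}$ and $\sigma(\gamma)=(-1)^{r(\beta+\kappa r/2)}$. Expressions $\sum_{r\geq1}x^rf_r(y,q)$ form a nilpotent Lie algebra under
\begin{equation}\label{eq:bracket}
[x^{r_1}f_1,x^{r_2}f_2]=x^{r_1+r_2}(r_1f_1\,\partial_zf_2-r_2f_2\,\partial_zf_1).
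\end{equation}
It has automorphisms $T\colon(x,y)\mapsto((-1)^\kappa xy^\kappa q^{-\kappa/2},\,y/q)$ and $\iota\colon x^rf(y)\mapsto-(-1)^{\kappa r}x^rf(1/y)$.

A \emph{datum} is a function $\Omega'(\gamma)$ that is invariant under $\gamma\mapsto\gamma e^H$ and vanishes for $\chi\gg0$ when $(r,\beta)$ is fixed. The Joyce--Song invariants are a datum. We put
\[U_\mu=\exp\sum_{\mu(\gamma)=\mu}\sigma(\gamma)\Omega'(\gamma)X^\gamma,\qquad\text{so that }T(U_\mu)=U_{\mu+1}.\]

Let $\CG$ be the smooth locus of the Weierstrass cubic over $\Spec\BC[E_4,E_6]$. It is a group scheme with a $\Gm$-action. Let $\FG_r$ be the sheaf of functions on $\CG$ of weight $-1-r(\kappa+c/2)$ that vanish to order $\kappa r$ along the zero section. Formula \eqref{eq:bracket} makes $\FG=\bigoplus\FG_r$ a sheaf of Lie algebras. On the Tate curve, the map
\begin{equation}\label{eq:frame}
f\mapsto(x\sA^{-\kappa}\Pi^c)^rf
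\end{equation}
identifies $\FG$ with the $T$-invariant analytic expressions. The element $-1\in\Gm$ acts by $\iota$.

A datum defines an $\exp\FG$-torsor on the rigid analytic Tate curve over $\BC((q))$. Its local sections are the collections $(g_\mu)$, indexed by the $\mu$ that are not slopes, such that
\[g_{\mu+}U_\mu=g_{\mu-},\qquad T(g_\mu)=g_{\mu+1}.\]
We set $g_0=g_{0+}U_0^{1/2}$.

\begin{definition}
A datum is \emph{modular} if its torsor is the restriction of a $\Gm$-equivariant $\exp\FG$-torsor on $\CG[1/\Delta]$.
\end{definition}

\begin{lemma}\label{lem:data}
Data correspond bijectively to torsors on the Tate curve, and likewise on each $\BC^*/q^\BZ$. A modular datum satisfies $\Omega'(\gamma^\vee)=\Omega'(\gamma)$, and it extends to a modular datum for larger $r_{\max}$. Its generating series converge for $0<|q|<1$ to the data of the fibres. An equivariant algebraic section satisfies $\iota g_0=g_0$.
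\end{lemma}

\begin{proof}
On an elliptic curve $\FG_r$ has degree $-\kappa r$. So $H^0=0$, and $H^1=\operatorname{coker}(T-1)$ has the basis $x^ry^\beta$ with $0\leq\beta<\kappa r$. The bijection follows by induction on $r$, and torsors have no automorphisms. The involution $\iota$ sends the torsor of $\Omega'(\gamma)$ to that of $\Omega'(\gamma^\vee)$, by $(g_\mu)\mapsto(\iota g_{-\mu})$. This gives both symmetry statements. A modular torsor is given by one cocycle on a cover by two invariant affines, and any lift of this cocycle extends it.

For convergence, consider the holomorphic functions $f$ on $\{0<|q|<1\}\times\BC^*$ such that every $f(q,q^ny)$ is meromorphic along $q=0$. They are also rigid analytic. After inverting $\sA$, the operator $T-1$ is surjective on them. Indeed, write the function with a large power of $\sA$ as denominator, split the numerator into positive and non-positive powers of $y$, and sum the iterates of $T^{-1}$ and of $T$ respectively. So the torsor of a datum with indeterminate coefficients has a section of this type away from the origin. The polar part of the section at $y=1$ determines the torsor. Thus the coefficients of the datum are related to algebraic coordinates on the space of torsors by a triangular polynomial substitution. Its coefficients are holomorphic for $0<|q|<1$ and meromorphic at $0$.
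\end{proof}

\subsection{A criterion for modularity}
Let $J_d=\sA^dH^0(\CG,\CO(d[0]))$ be the space of weak Jacobi forms of index $d/2$, where $\sA$ has weight $-1$. The ring $J$ is generated over $\BC[E_4,E_6]$ by $\sA$, $\sB=\sA^2\wp$ and $\sC=\sA^3\wp'$. Put $\sD=\sA^4\wp''$. The singular points of the cubics are given by $\sC=\sD=0$. So the open sets $\CG_\sC$ and $\CG_\sD$ are affine and cover $\CG$.

Suppose that two data agree below $r=r_{\max}$, and let $\Omega^\circ$ be their difference. It is a formal section near the cusp of the bundle $H^1(\FG_r)$ on $\mathcal M_{1,1}$. For $\psi\in J_{\kappa r}[1/\Delta]$ of weight $4+cr/2$ put
\begin{equation}\label{eq:pairing}
(\Omega^\circ,\psi)=[q^0y^0]\ \Pi^{-cr}\psi\sum_{0\leq\mu(\gamma)<1}\sigma(\gamma)\Omega^\circ(\gamma)y^\beta q^{-\chi}.
\end{equation}
The coefficient of $y^0$ is Serre duality on the fibre, and the coefficient of $q^0$ is the residue at the cusp. By Serre duality on $\overline{\mathcal M}_{1,1}$, as in \cite[Theorem 3.1]{Bo}, $\Omega^\circ$ is an algebraic section if and only if all these pairings vanish. In that case one datum is modular if the other is.

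Summing over the fibres of multiplication by $2$ defines a trace $\tr\colon J_{4d}\to J_d[1/\Delta]$, which preserves the weight.

\begin{lemma}\label{lem:trace}
Every element of $J_d[1/\Delta]$ lies in $\tr^n(J_{4^nd})$ for all large $n$.
\end{lemma}

\begin{proof}
The map $[2]\colon\CG\to\CG$ is \'etale. So the image of the trace $[2]_*\CO\to\CO[1/\Delta]$ is a $\mathcal D$-submodule containing $\CO$. It is larger than $\CO$: on the Tate curve, $\tr(\wp'^{-2})$ has a pole at $q=0$. The divisor $\Delta=0$ is irreducible and smooth over a cuspidal curve, so it is a topological manifold. By the Riemann--Hilbert correspondence $\CO[1/\Delta]/\CO$ is therefore simple, and the trace is surjective.

Applying this on the affines $\CG_\sC$ and $\CG_\sD$, we find $e$ with $\sC^e/\Delta,\ \sD^e/\Delta\in\tr J$. By the projection formula $\psi/\Delta\in\tr J$ for all $\psi\in(\sC,\sD)^{2e}$. The duplication formulas are $[2]^*\sA=-\sA\sC$ and $[2]^*\sB=\frac14\sD^2-2\sB\sC^2$, and $\sC^2\in(\sA,\sB)$. So for $d>0$, a high iterate of $[2]^*$ maps $J_d$ into $(\sC,\sD)^{2e}$. Since $\tr[2]^*=4$, this treats simple poles along $\Delta$. Induction on the order of the pole finishes the proof.
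\end{proof}

Here and below $d>0$.

\section{Proof of Theorem \ref{thm:B}}\label{sec:proof}

\begin{theorem}\label{thm:modular}
The datum $\Omega$ is modular.
\end{theorem}

\subsection{The relation in generating form}
Put $\epsilon(r)=(-1)^{\kappa r(r-1)/2+r\chi(\CO_X(H))}$. Let $\overline Z_r$ be $\epsilon(r)/Z_0$ times the part of $Z$ with $\gamma_1=2rH$, so that $\overline Z_0=1$. Consider a decomposition with summands $\gamma_i$, their duals, and an orthogonal summand of class $2r_0H$. By \eqref{eq:sign} its sign is $\epsilon(r)\epsilon(r_0)\prod\sigma(\gamma_i)$, where $r=r_0+\sum r_i$. So with our normalization each summand contributes the sign $\sigma(\gamma_i)$.

Let $k$ be a large power of $2$. The inverse Euler class of $R\Gamma(\BF\otimes L)$ is $\exp\frac12\langle t_m,\BF\rangle$, where
\[t_m=-\td_X\big(e^{kH}\log(m+b)+e^{-kH}\log(m-b)\big).\]
The constant term of $t_m$ is a rescaling, and the other terms are $O(1/m)$. Hence, expanding in $1/m$ with $\Lambda m$ fixed,
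\begin{equation}\label{eq:small}
\overline Z_r(t+t_m)=m^{-k^2\kappa r}\big(\overline Z_r(t)|_{\Lambda\mapsto\Lambda m}+O(1/m)\big).
\end{equation}
For the same reason Theorem \ref{thm:points} applies to $t+t_m$, with polynomials taken in
\[\CR=R'[u]((1/m))((\Lambda)).\]

On zero-dimensional complexes the inverse Euler class is a polynomial in $m$. So the coefficients of $Z_0(t+t_m)$, and those of $\sL$ and $u$, are polynomials in $m$. Identify $H^2(X)$ with $\BC$ by means of $H$, and put $y=e^z$. For the source $t+t_m$, \eqref{eq:fields} becomes
\begin{equation}\label{eq:background}
q=y_+y_-,\quad y=\Big(\frac{y_-}{y_+}\Big)^k,\quad y_\pm\doteq\frac{\Lambda(m\pm a)}{(2a)^4},\quad x\doteq(m^2-a^2)^{-k^2\kappa/2}(2a)^{-c/2}.
\end{equation}
Here $\doteq$ is equality up to a factor in $R'[m,a^{\pm1}][[\Lambda]]$ that is $1$ modulo $\Lambda$ and nilpotents.

Consider functionals $\Xi(t)$ which, in each order in $\Lambda$, depend on finitely many Taylor coefficients of $t$ at $b=0$ and $b=\pm m$. Define
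\[(X^\gamma(a)\Xi)(t)=X^\gamma_{t+t_m}(a)\,\Xi(t+s_\gamma).\]
In each order this is a rational function of $a$ with poles at $0$ and $\pm m$. Put
\[J_{-m}(X^\gamma)=-\int_E\Res_{a=-m}X^\gamma(a)\,da,\qquad J_0(X^\gamma)=-\frac12\int_E\Res_{a=0}X^\gamma(a)\,da .\]

Let $\Psi=\sum\Psi_r$ be the integral of $\Lambda^{-\chi}\exp\frac12\langle t,\BF\rangle/e(N^{1/2})$ over $\FP^0\times\FN$, normalized by $\epsilon(r)/Z_0(t+t_m)$. Corollary \ref{cor:relation}, applied with every insertion $m^j$, says that
\begin{equation}\label{eq:regular}
\Psi_r(t)\in R[m]((\Lambda)).
\end{equation}

By Proposition \ref{prop:JS}(3), the integral over $\FP^0$ is obtained from the integral over $\FP^{\mu_0-k}$ by applying operators $\mathsf e_\gamma$. By \eqref{eq:vertex}, $\mathsf e_\gamma$ acts on generating functions as $\sigma(\gamma)J_{-m}(X^\gamma)$. Indeed, both take the residue at $a=-m$ of the inverse Euler class for the total decomposition. Thus
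\begin{equation}\label{eq:Psi}
\Psi=J_{-m}(U)\big(\overline Z(t+t_m)+\Xi_\partial\big),\qquad U=U_0^{1/2}\prod_{\mu_0-k<\mu<0}U_\mu ,
\end{equation}
with larger slopes on the left. The first term comes from the pair with $F=0$.

The \emph{boundary term} $\Xi_\partial$ comes from the other pairs in $\FP^{\mu_0-k}$. Their virtual dimension is $\chi(F\otimes L)$, so they have $\rho>0$. The Harder--Narasimhan slopes of $F\otimes L$ lie between $-\mu_0$ and $\mu_0$. Hence their virtual dimension is bounded \emph{independently of $k$}.

\subsection{Removing the boundary term}
Let $\ell\in H^4(X)$ be dual to $H$. For $j\geq1$ let $p_j$ be the derivative in the direction $t_2=\ell\,\sL^{-1}(u^j)$, where $\sL$ is taken for the total source. These operators commute, and they preserve polynomiality in $m$. By \eqref{eq:fields},
\begin{equation}\label{eq:powersum}
[p_j,X^\gamma(a)]=r\,u(a)^jX^\gamma(a).
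\end{equation}
Let $\CI_r\subset\BC[p_1,p_2,\dots]$ be the ideal of relations among the power sums of $r$ variables $u_1,\dots,u_r$. By Theorem \ref{thm:points}, $\sd=\omega^{12}\Delta(q)$ is a polynomial in $u$. When $t_0$ is independent of $\xi$, let $\sN_r$ be $\prod\sd(u_i)$, written in terms of $p_1,\dots,p_r$.

\begin{lemma}\label{lem:boundary}
There is an $N$, independent of $k$ and $t$, such that $\CI_r^N$ kills $\overline Z_r$, and such that $\sN_r^N$ kills the degree $r$ part of $J_{-m}(U)\Xi_\partial$ whenever $t_0$ is independent of $\xi$.
\end{lemma}

\begin{proof}
Consider a term of \eqref{eq:Psi} of degree $r$, other than $\overline Z_r(t+t_m)$. It is obtained, by residues and by integration over copies of $E$ and over a space $B$ of pairs of class $r_BH$, from an expression
\[C\cdot\overline Z_{r_0}\Big(t+t_m+s_B+\sum_is_{\gamma_i}\Big),\qquad r_0+r_B+\sum r_i=r,\quad r_0<r.\]
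Here $s_B$ is the source given by the Euler class of the tensor product with the family over $B$. The function $\log C$ is affine-linear in $t_2$, by Lemma \ref{lem:universal}. Modulo $H^{>0}(B)$ the family over $B$ is constant. So, modulo $H^{>0}(B)$, the operator $p_j$ acts on this expression as
\begin{equation}\label{eq:split}
p_j^{\mathrm{in}}+r_B\,u(-m)^j+\sum_ir_i\,u(a_i)^j,
\end{equation}
where $p_j^{\mathrm{in}}$ acts on $\overline Z_{r_0}$. All these operators commute. Hence $\CI_r$ acts through the ideal generated by $\CI_{r_0}$ and $H^{>0}(B)$. By induction and the bound on the virtual dimension, a power of $\CI_r$ independent of $k$ kills the term.

By \eqref{eq:regular}, $f\overline Z_r(t+t_m)$ is then polynomial in $m$ for all $f\in\CI_r^N$. By \eqref{eq:small}, its coefficient of $\Lambda^n$ is $m^{n-k^2\kappa r}$ times a series in $1/m$, whose leading term is the corresponding coefficient of $f\overline Z_r(t)$. Taking $k$ large shows that this coefficient vanishes.

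For a boundary term $r_B>0$. Moreover $\sd$ vanishes at $a=-m$, because $q$ does. By \eqref{eq:split}, $\sN_r$ then also acts through the ideal generated by $\CI_{r_0}$ and $H^{>0}(B)$.
\end{proof}

\subsection{The Lie algebra action}
Suppose that $\Xi$ does not depend on $t'$; this property is preserved by the $X^\gamma(a)$. Then $\Xi(t+s_\gamma)$ is independent of $\chi$ and polynomial in $\beta$. Replacing $\beta$ by $\partial_z$ defines $\psi(a)\Xi$ for every $\psi=x^rf(y,q)$ into which \eqref{eq:background} can be substituted. In this way:
\begin{enumerate}
\item $J_{-m}(\psi)$ is defined for $f\in\BC((y_-))((y_+))$;
\item $J_0(\psi)$ is defined for $f\in\BC((z))((q^{1/2}))$, by expanding in $a/m$.
\end{enumerate}
Call $\psi$ \emph{global} if $f\in\BC[[y_+,y_-]][q^{-1},(y_+-y_-)^{-1}]$. Then both operators are defined. We apply them only to functionals obtained from $1$ by finitely many such operators.

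\begin{lemma}\label{lem:ward}
The map $J_{-m}$ is a representation of the Lie algebra \eqref{eq:bracket}, and $J_0$ is a representation of its $\iota$-invariant part. The two commute. If $\psi$ is global and $\iota$-invariant, then $J_0(\psi)+J_{-m}(\psi)$ preserves polynomiality in $m$.
\end{lemma}

\begin{proof}
By definition $X^\gamma(a)X^{\gamma'}(a')\Xi$ is the product of
\[1+[\xi=\xi']\Big(\frac{r'\beta-r\beta'}{a-a'}+\frac{r'\beta+r\beta'}{a+a'}\Big)\]
with a factor that is symmetric in the two operators and regular along $a=\pm a'$. This factor restricts to $X^{\gamma+\gamma'}(a)\Xi$ on $a=a'$, $\xi=\xi'$. Also $X^{\gamma^\vee}(-a)=(-1)^{\kappa r}X^\gamma(a)$. So the residue of $\psi$ at a point equals the residue of $\iota\psi$ at the opposite point. Exchanging the order of residues gives the commutation relations. They are bidifferential identities in $f$, so they extend from monomials.

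For global $\psi$, each coefficient of $\psi(a)\Xi$ is rational, with poles at $0$ and $\pm m$; here we use that $y_+-y_-\doteq\Lambda(2a)^{-3}$. If $\psi$ is invariant, the residue theorem identifies $J_0+J_{-m}$ with half the residue at $a=\infty$. At infinity, $s_\gamma$ and all the functions in \eqref{eq:background} expand with coefficients polynomial in $m$.
\end{proof}

\begin{proposition}\label{prop:model}
Let $\Omega'$ be a modular datum, with product $U'$ as in \eqref{eq:Psi}. Restrict to sources with $t_0$ independent of $\xi$. There are functionals $\overline Z{}'_r$ and an integer $N$, independent of $k$, such that $\overline Z{}'_0=1$, the $\overline Z{}'_r$ satisfy \eqref{eq:small} and $\CI_r\overline Z{}'_r=0$, and
\[\sN_r^N\big(J_{-m}(U')\,\overline Z{}'(t+t_m)\big)_r\in R[m]((\Lambda)).\]
\end{proposition}

\begin{proof}
\emph{Step 1: Two trivializations.} Choose an equivariant section $g'$ of the torsor on the affine $\CG_\sC[1/\Delta]$. On the Tate curve its coefficients are entire functions divided by powers of $\sC$. So those of $g'_0$ lie in $\BC[[z]]((q))$. We define
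\[\overline Z{}'=J_0(g_0')^{-1}\cdot1 ,\]
using the source $t$ in place of $t+t_m$. It satisfies \eqref{eq:small}, and $\CI_r\overline Z{}'_r=0$ by \eqref{eq:powersum}.

For large $N$, the cocycle of the torsor on $\CG_\sC\cap\CG_\sD$ lies in $\FG^N=\bigoplus\Delta^{-Nr}\FG_r$. So the torsor extends to an $\exp\FG^N$-torsor on $\CG$, and $g'$ extends over $\CG_\sC$. Enlarge $N$ so that the coefficient of $x^r$ in $\log g'_{\mu_0}$ lies in $q^{-Nr}\BC(y^{1/2})[[q]]$.

Pull the extended torsor back by the \'etale map $[2k]$ to the affine scheme
\[V=\Spec\BC[\wp,\wp'^{\pm1},\wp'']\subset\CG .\]
There it has an equivariant section $g$. We take $y_-$ as the coordinate of the point of $V$, which is consistent with $y=y_-^{2k}q^{-k}$. The coefficients of $g_0$ are entire functions of $y_-$ divided by powers of $\sA(y_-^2)$. Up to a monomial and a unit of $\BC[[y_+,y_-]]$, this denominator is $y_+-y_-$. So $g_0$ is global, and it is $\iota$-invariant. Write $g=\mathsf r\,g'$, where $\mathsf r$ is a section of $\exp\FG^N$ on $V\cap[2k]^{-1}\CG_\sC$.

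We have $U'=g_0^{-1}g_{\mu_0-k}$ and $g_0'^{-1}=g_0^{-1}\mathsf r$. By Lemma \ref{lem:ward},
\begin{equation}\label{eq:factor}
J_{-m}(U')\,\overline Z{}'(t+t_m)=(J_0+J_{-m})(g_0)^{-1}\,J_{-m}(g_{\mu_0-k})\,J_0(\mathsf r)\cdot1 .
\end{equation}
By \eqref{eq:powersum}, applying $\sN^N$ replaces $x$ by $\sd^Nx$ in every factor. After this substitution the first factor still preserves polynomiality in $m$, by the proof of Lemma \ref{lem:ward}. We show that the other two factors then fix $1$.

\emph{Step 2: The residue at $0$.} We have $y_-=q^{1/2}e^{z/2k}$. Taylor expansion at the half period and Theorem \ref{thm:points} show that $\omega^2\wp$, $\omega^3\wp'$ and $\omega^4\wp''$, evaluated at $y_-$, lie in $\CR$. Since $\wp'(y_-)$ is $y_--y_+$ times a unit, $\omega^3\wp'\doteq-\Lambda$ is invertible. So they define a point of $V(\CR)$.

Its image under $[2k]$ has logarithm $z/\omega=-k/m+\cdots$, which is a unit of $\CR$. So $\omega^3\wp'(y)$ is a unit, and the image lies in $\CG_\sC$. Let $\psi$ be the component of $\log\mathsf r$ of degree $r$, corresponding to $f$ under \eqref{eq:frame}. Then
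\[\sd^{Nr}\psi\,da=\big(x(\sA/\omega)^{-\kappa}(\Pi^2\omega)^{c/2}\big)^r\cdot\sd^{Nr}\omega^{-1-r(\kappa+c/2)}f\cdot du .\]
The first factor lies in $\CR$ by Theorem \ref{thm:points}(3). The second is the value of the regular function $\Delta^{Nr}f$ at our point. So the form lies in $\CR\,du$, and it has no residue at $a=0$.

\emph{Step 3: The residue at $-m$.} We have $g_{\mu_0-k}=\mathsf r\cdot T^{-k}g'_{\mu_0}$. By \eqref{eq:background}, both $T^{-k}x=xy^{-k\kappa}q^{-k^2\kappa/2}$ and $T^{-k}y=y_-^{2k}$ are units at $a=-m$. In these variables, the degree $r$ components of both factors have a pole of order at most $Nr$ in $q$. They become regular at $a=-m$ after multiplication by $\sd^{Nr}$.
\end{proof}

\subsection{The induction}
We prove Theorem \ref{thm:modular} by induction on $r=r_{\max}$, together with the statement
\begin{equation}\label{eq:hyp}
\sN_r^N(\overline Z_r-\overline Z{}'_r)=0\quad\text{for large }N .
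\end{equation}
By Lemma \ref{lem:data} there is a modular datum $\Omega'$ that agrees with $\Omega$ below $r$. We lift the section $g'$ chosen at the previous stage. Put $\Omega^\circ=\Omega-\Omega'$ and
\[F^\circ=\sideset{}{'}\sum_{\mu_0-k<\mu(\gamma)\leq0}\sigma(\gamma)\Omega^\circ(\gamma)X^\gamma ,\]
where a prime gives weight $\frac12$ to the closed endpoints.

\emph{Step 1: A linear relation.} Subtract the expression of Proposition \ref{prop:model} from $\sN_r^N\Psi_r$. For large $N$, independent of $k$, the boundary terms vanish by Lemma \ref{lem:boundary}. So do the terms containing $\overline Z_{r_0}-\overline Z{}'_{r_0}$ with $r_0<r$. Indeed, by \eqref{eq:split} the operator $\sN_r$ acts on them through the ideal $(\sN_{r_0},\CI_{r_0})$, which acts nilpotently by \eqref{eq:hyp} and Lemma \ref{lem:boundary}. What remains is
\begin{equation}\label{eq:linear}
\sN_r^N\Big((\overline Z_r-\overline Z{}'_r)(t+t_m)+J_{-m}(F^\circ)\cdot1\Big)\in R[m]((\Lambda)).
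\end{equation}

Apply $p_1^j$, and differentiate at $t=0$ in the direction $\ell\cdot\mathrm{pt}_E$. Put $n=k^2\kappa r$ and $\Lambda'=\Lambda m$. By \eqref{eq:small},
\[\Res_{a=-m}u^j\sd^{Nr}F^\circ\,da\in\BC[m]((\Lambda))+m^{-n}\BC[[1/m]]((\Lambda')).\]
No monomial $\Lambda^i\Lambda'^{\,l}$ with $i<n$ and $l<0$ occurs on the right. So for every polynomial $P$,
\begin{equation}\label{eq:triple}
\Res_{\Lambda=0}\ \Res_{\Lambda'=0}\ \Res_{a=-m}\ \Lambda^{-n}\,\sd^{Nr}\,P(u,\Lambda,\Lambda')\,F^\circ\,da\,d\Lambda'\,d\Lambda=0 .
\end{equation}

\emph{Step 2: A change of variables.} At $t=0$ everything is homogeneous, with $a,m$ of degree $1$ and $\Lambda$ of degree $3$. The series $\omega^2\wp$, $\omega^3\wp'$, $\omega^4\wp''$ at $y_-$ lie both in $\CR$ and in $\BC[m,a^{\pm1}][[\Lambda]]$. So they are homogeneous polynomials in $u,m,\Lambda$. The expansion $\wp(y_-)=\frac1{12}+y_-+y_++\cdots$ determines them:
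\[\omega^2\wp=u/3,\qquad\omega^3\wp'=-\Lambda,\qquad\omega^4\wp''=2\Lambda' .\]
In the same way, by Theorem \ref{thm:points}(3) and \eqref{eq:background}, the series
\[x\,(\Pi^2\omega)^{c/2}\big(\sA(y_-/y_+)/\omega\big)^{-k^2\kappa}\]
is a homogeneous polynomial of degree $0$, hence a constant. Since $\sA(y_-/y_+)=y_-^2q^{-1/2}\wp'\sA(y_-)^4$, we obtain, up to a non-zero constant,
\[\Lambda^{-n}x^r=\omega^{-4n-cr/2}\,\Pi^{-cr}\,\sA(y_-)^{4n}\,(y_-^2q^{-1/2})^n .\]
The last factor turns $y^\beta q^{-\chi}$ into $y_-^{2k\beta}q^{-\chi}$ for the class $\gamma e^{kH}$.

The Weierstrass equation and Ramanujan's identities give, again up to a constant,
\[du\,d\Lambda\,d\Lambda'=\omega^9\Delta\,\frac{d\omega}\omega\frac{dy_+}{y_+}\frac{dy_-}{y_-}.\]
The leading terms of $\omega,y_+,y_-$ are monomials in $m,a+m,\Lambda$ with a unimodular exponent matrix. So the iterated residue \eqref{eq:triple} is a constant term in the new variables.

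Take $P$ homogeneous of weight $4n+cr/2-12Nr-8$, so that $\omega$ cancels. For large $N$ this weight is at most $4n$. Then $\varphi=\sA^{4n}P(3\wp,-\wp',\wp''/2)$ runs through all the elements of $J_{4n}$ of weight $cr/2-12Nr-8$. Equation \eqref{eq:triple} becomes
\begin{equation}\label{eq:ct}
[q^0y_-^0]\ \Pi^{-cr}\,\Delta^{Nr+1}\varphi(y_-)\sideset{}{'}\sum_{\mu_0<\mu(\gamma)\leq k}\sigma(\gamma)\Omega^\circ(\gamma)\,y_-^{2k\beta}q^{-\chi}=0 .
\end{equation}

\emph{Step 3: Modularity.} For $0\leq\mu(\gamma)<\mu_0$ the numbers $\chi$ are bounded above. So for large $N$ we may add these terms to \eqref{eq:ct}, since they contribute zero. The contribution of slope $\mu$ is periodic in $\mu$ with period $2k$. It is even in $\mu$, because $\Omega^\circ(\gamma^\vee)=\Omega^\circ(\gamma)$ and $\varphi$ has parity $(-1)^{\kappa r}$. So the sum over $0\leq\mu<2k$ also vanishes.

This sum is the pairing of $\Delta^{Nr+1}\varphi$ with the pullback of $\Omega^\circ$ by $[2k]$. Hence, for $2k=2^i$,
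\[(\Omega^\circ,\ \Delta^{Nr+1}\tr^i\varphi)=0 .\]
The integer $N$ does not depend on $k$. By Lemma \ref{lem:trace}, all the pairings \eqref{eq:pairing} therefore vanish. So $\Omega$ is modular up to rank $r$.

\emph{Step 4: Closing the induction.} We may now take $\Omega'=\Omega$, so that $F^\circ=0$ in \eqref{eq:linear}. Comparing with \eqref{eq:small} for large $k$, as in the proof of Lemma \ref{lem:boundary}, gives \eqref{eq:hyp}. \qed

\section{From torsors to mock modular forms}\label{sec:mock}

We deduce Theorem \ref{thm:A}. The series $h_{r,\beta}$ converge by Theorem \ref{thm:modular} and Lemma \ref{lem:data}. We will show that the $\widehat h_{r,\beta}$ are the coefficients of the harmonic representative of the torsor.

\subsection{Harmonic representatives}
Fix $\tau$, and put $\nu=\log|y|/\log|q|$. Write smooth sections of $\FG$ as $\sum x^ry^\beta f_{r,\beta}(\nu)$. The Dolbeault operator is then $\partial_\nu$. For $s>0$ define a bracket on smooth sections by replacing $\partial_z$ in \eqref{eq:bracket} with
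\[D_s=y\partial_y-\frac1{4\pi s}\partial_\nu .\]
It extends the bracket of holomorphic sections, and $D_{\tau_2}$ is the holomorphic derivative. A smooth section $\sa$ defines a torsor, whose sections are the solutions of $g^{-1}\partial_\nu g=-\sa$. The torsor of a datum corresponds to $\sa=\sum_\mu\delta(\nu-\mu)\log U_\mu$.

With $\mu=\beta/\kappa r$, consider $\sa=\sum\sa_{r,\beta}$, where
\[\sa_{r,\beta}=\sigma(\gamma)\,h_{r,\beta}(\tau;s)\,q^{-\frac{\beta^2}{2\kappa r}-\frac{cr}{24}}\,x^ry^\beta\,\sqrt{2\kappa rs}\;e^{-2\pi\kappa rs(\nu-\mu)^2}.\]
It satisfies $D_s\sa_{r,\beta}=\kappa r\nu\,\sa_{r,\beta}$. For $s=\tau_2$ this says that $\sa\,\bar\partial\nu$ is harmonic for the metrics of constant curvature on the $\FG_r$.

\begin{lemma}\label{lem:harmonic}
For all $s\geq\tau_2$, the section $\sa$ defines the torsor of $\Omega$ on $\BC^*/q^\BZ$.
\end{lemma}

\begin{proof}
The operator $\nabla=\partial_s-\frac\nu s\partial_\nu$ commutes with $D_s$, so it is a derivation of the family of brackets. Put $B=-\sum\frac{\nu+\mu}{2s}\sa_{r,\beta}$ and consider the system
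\[g^{-1}\partial_\nu g=-\sa,\qquad g^{-1}\nabla g=-B .\]
It is $T$-invariant, because $TB=B+\sa/s$ and $T\nabla T^{-1}=\nabla+\frac1s\partial_\nu$. It is integrable if and only if
\[\partial_s\sa-\partial_\nu(\nu\sa/s)-\partial_\nu B=-[\sa,B].\]
On the left the derivatives of the Gaussians cancel, and only the terms with $\partial_sh_{r,\beta}$ remain. On the right, the degree $r$ part is
\[-\frac1{8\pi s^2}\sum_{r_1+r_2=r}r_1\sa_{r_1}\sa_{r_2}=-\frac r{16\pi s^2}\sum_{r_1+r_2=r}\sa_{r_1}\sa_{r_2}.\]
The product of two of our normalized Gaussians is the Gaussian of the sum of the classes, times $\sqrt{2\kappa sr_1r_2/r}\,e^{-2\pi sd^2/\varkappa}$. Also $\sigma(\gamma_1)\sigma(\gamma_2)=(-1)^d\sigma(\gamma_1+\gamma_2)$. So integrability is exactly the derivative of \eqref{eq:completion} in $s$. Hence the torsor does not depend on $s$.

Now let $s\to\infty$. Cut off each Gaussian to a fixed small neighbourhood of its slope. The error is exponentially small in every $C^j$ norm, and the norms of $\sa$ grow polynomially. The datum of the torsor is a polynomial in $1/s$ and a continuous polynomial in $\sa$, so the cut-off does not affect its limit. After the cut-off, the transition across a slope is a path-ordered exponential that involves only classes of that slope. In the variable $\sqrt s(\nu-\mu)$, each bracket in it is $O(s^{-1/2})$. So it converges to $U_\mu$.
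\end{proof}

\subsection{The transformation law}
By Hodge theory and induction on $r$, each torsor has a unique harmonic representative. By Theorem \ref{thm:modular} and Lemma \ref{lem:harmonic}, the form $\sa\,\bar\partial\nu$ at $s=\tau_2$ is therefore $\mathrm{SL}_2(\BZ)$-invariant. So its Serre pairing with any $\psi$ as in \eqref{eq:pairing} is modular of weight $2$. Write
\[\eta^{-cr}\psi=\sum_{\beta\bmod\kappa r}f_\beta\,\vartheta_\beta,\qquad\vartheta_\beta=\sum_{\beta'\equiv\beta}(-1)^{r(\beta'+\kappa r/2)}\,q^{\beta'^2/2\kappa r}\,y^{-\beta'} .\]
The Gaussians have integral $1$, so unfolding shows that the pairing is $\sum f_\beta\widehat h_{r,\beta}$.

By Poisson summation, $\tau\mapsto-1/\tau$ acts on the $\vartheta_\beta$, with $\beta=j+\kappa r^2/2$, by the usual exponential factor times the unitary matrix
\[i^{-\kappa r^3}(\kappa r)^{-1/2}\,e^{-2\pi ijl/\kappa r}\]
times $\sqrt{-i\tau}$. It acts on $\eta^{-cr}\psi$ by the same exponential factor times $i^{cr/2}\tau^4$. The vectors $(f_\beta)$ span the subspace with $f_{-\beta}=f_\beta$ at a general point, and $\widehat h_r$ has the same symmetry. Hence
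\[\widehat h_r^{\,j}(-1/\tau)=i^{-\kappa r^3-cr/2}\,\frac{\sqrt{-i\tau}}{\tau^2\sqrt{\kappa r}}\sum_le^{-2\pi ijl/\kappa r}\,\widehat h_r^{\,l}(\tau).\]
Since $\kappa r^3+cr/2=6\chi(\CO_X(rH))$, this is the formula of Theorem \ref{thm:A}. The formula for $\tau\mapsto\tau+1$ follows from \eqref{eq:completion}. \qed

\end{document}
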